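\documentclass{amsart}
\usepackage{amssymb}

\def\p{\partial}
\def\w{\wedge}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\hh}{{\mathbf h}}
\newcommand{\e}{\varepsilon}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Av}{\operatorname*{Av}}

\begin{document}

\title{KdV flows, $A_n$ singularities and unstable cohomology of $\M_g$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Tautological classes on the moduli space $\M_g$ of smooth curves have weight
equal to their degree. For every $s\geq 1$ we construct classes whose weight
exceeds their degree $k$ by $s$. For large $g$ they exist in all degrees of
the parity of $s$ in an interval of length about $2g/(4s+3)$ below $2g$, and
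their number grows exponentially with $\sqrt{2g-k}$. In particular, the
non-tautological part of $H^k(\M_g;\QQ)$ has dimension at least
$e^{c\sqrt g}$ throughout a linear range of degrees, both even and odd.
The classes are secondary invariants of the double ramification cycle. They
are labeled by symmetric polynomials dual to the arc space of the critical
scheme of an $A_n$ singularity, and we detect them by means of a first order
deformation of the dispersionless KdV hierarchy.
\end{abstract}

\maketitle

\section{Introduction: Hierarchies and moduli spaces.}

The theorem of Witten and Kontsevich \cite{W, Ko} attaches the KdV hierarchy
to the $A_1$ singularity, and Givental's theorem \cite{Gi} attaches the $n$KdV
hierarchy to $A_{n-1}$. A major use of such structures is to learn about the
moduli spaces of curves themselves. For instance, Givental's potentials extend
across the caustic \cite{Gi}, and the counterpart of this fact for the
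cohomology classes of the $A_2$ theory yields Pixton's relations \cite{PPZ}.
This information concerns tautological classes. Our aim is to use the KdV
flows in order to produce cohomology of $\M_g$ outside the tautological ring.

We take cohomology with rational coefficients. By Harer stability and the
theorem of Madsen and Weiss \cite{MW}, $H^k(\M_g)$ is tautological for
$k\leq (2g-2)/3$. The Euler characteristic \cite{HZ} shows that almost all of
the cohomology is non-tautological, but does not locate it. Chan, Galatius and
Payne \cite{CGP}, and then Payne and Willwacher \cite{PW}, found large families
of classes in degrees close to $4g$. Loci of double covers give
non-tautological algebraic classes in degrees $2g-2$ and higher \cite{vZ, A+};
see \cite{La} for a recent survey. The closest precedent for our classes is
Tommasi's group $H^5(\M_4)=\QQ(-3)$, whose weight exceeds its degree by one
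\cite{To}.

Recall that the weights of $H^k(\M_g)$ are at least $k$, and that algebraic
classes lie in the pure part $W_kH^k$. For $s\geq 1$ and $m\geq 0$ put
\[ k=2g-4-3s-2m, \]
and let $\beta(g,s,m)$ be the multiplicity of the Tate structure
$\QQ(-\frac{k+s}{2})$ in $\Gr^W_{k+s}H^k(\M_g)$. Let $p_r(m)$ be the number of
partitions of $m$ with parts of $r$ colors, that is, the coefficient of $q^m$
in $\prod_{i>0}(1-q^i)^{-r}$.

\medskip

{\bf Theorem 1.} {\em (a) If $g\geq 24(s+1)^2(s+m)$, then
$\beta(g,s,m)\geq p_{s+1}(m)$.

(b) Given $s\geq 1$ and $0<\alpha<1/(4s+3)$, there is $\delta>0$ such that
\[ \beta(g,s,m)\geq p_{s+1}(\lfloor \delta m\rfloor) \]
for all sufficiently large $g$ and all $0\leq m\leq \alpha g$.}

\medskip

Thus the weight filtration of $H^k(\M_g)$ becomes arbitrarily long already in
degrees below $2g$. Some consequences are listed in Section 7. The theorem
gives lower bounds only, and we do not claim that its ranges are optimal.

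The idea is as follows. The dispersionless KdV hierarchy consists of the flows
$\dot x=x^Jx'/J!$ on functions $x(y)$. The flows with $J\geq n$ are stationary
on the scheme of arcs $x(y)$ satisfying $x(y)^n=0$, that is, of arcs in the
critical scheme of the $A_n$ singularity. In Buryak's construction of
hierarchies from double ramification cycles \cite{Bu1}, these flows are the
contributions of rational components. Once such contributions are made to
vanish, certain integrals over configurations of points on a curve have no
boundary terms, and so define cohomology classes of $\M_g$. Linear functionals
on the coordinate ring of the arc scheme are symmetric polynomials which vanish
when $n$ variables coincide. This is the {\em wheel condition} of Feigin and
Stoyanovsky \cite{FS}, and we work directly with such polynomials.

Section 2 collects the facts we need about theta forms. In Section 3 we
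construct the classes and compute their residues on boundary strata
(Theorem 2). Section 4 evaluates the resulting Hodge integrals on wheel
polynomials (Theorem 3). In Section 5 we build polynomials that isolate a
single type of term in the answer. In Section 6 a positivity argument gives
Theorem 4, from which Theorem 1 is deduced in Section 7. The use of the class
$\lambda_g\lambda_{g-1}$ for detecting cohomology of $\M_g$ goes back to Faber
\cite{Fa}; see \cite{Pi} for a recent development of that method.

\section{Theta forms.}

Let $\M^{ct}_{g,n}$ be the moduli space of curves of compact type. All spaces
are treated as orbifolds. The universal Jacobian is a flat bundle of real tori
of dimension $2g$, and its polarization is a closed $2$-form with constant
coefficients in flat coordinates along the fibers. A combination $D$ of the
marked points with integer coefficients $a_i$, $\sum a_i=0$, defines a section.
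Denote by $\theta(D)$ the pull-back of the polarization by this section. It
depends quadratically on the $a_i$. We write $\theta(D,D')$ for the
corresponding bilinear expression and put $\Theta_g(D)=\theta(D)^g/g!$.

Since $\theta(D)^{g+1}=0$ as a form for all $D$, we have
\begin{equation}\label{van}
\Theta_g(D)\w\theta(D,D')=0 .
\end{equation}
According to Hain \cite{Ha} (see also \cite{GZ}), the form $\Theta_g(D)$
represents the double ramification cycle on $\M^{ct}_{g,n}$, and
\begin{equation}\label{hain}
[2\theta(D,D')]=\sum_i a_ia'_i\,\psi_i-\sum_{\delta}a_\delta a'_\delta\,\delta .
\end{equation}
Here $\delta$ runs over the boundary divisors, and $a_\delta$, $a'_\delta$ are
the degrees of $D$, $D'$ on one (and the same) side of the node.

On a boundary stratum, $\theta(D)$ is the sum of the theta forms of the
components, where the branches of the nodes receive the coefficients that make
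the degree on each component zero. Let $\delta_S$ denote the divisor on which
the marked points from a set $S$ lie on a rational tail. Then the pull-back of
$\theta(D)$ to $\delta_S$ depends on the $a_i$ with $i\in S$ only through their
sum.

We need two further facts. First, for $h\geq 1$ the class
$\lambda_h\lambda_{h-1}$ vanishes on all boundary divisors of $\Mb_{h,n}$ other
than the $\delta_S$ \cite{Fa}. Second, a class on $\Mb_{g,n}$ which vanishes on
the normalizations of several boundary divisors vanishes on their union
(\cite{De}, III, 8.2). It is then represented by a form which is zero near this
union.

\section{Secondary classes and their residues.}

For polynomials $P(a_1,\dots,a_N)$ and $L(y_1,\dots,y_N)$ put
\[ \lan P,L\ran=P(\p_{y_1},\dots,\p_{y_N})L\,|_{y=0}. \]
If $L$ is invariant under simultaneous translations of the variables, this
depends only on the restriction of $P$ to the hyperplane $\sum a_i=0$. We will
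repeatedly use the following observation:

\smallskip
$(*)$ {\em if $P$ depends on the $a_i$, $i\in I$, only through their sum, and
$L$ vanishes when the $y_i$, $i\in I$, coincide, then $\lan P,L\ran=0$.}
\smallskip

Fix $s\geq 1$ and integers $J_0,\dots,J_s>s$, and let $J_*$ be the smallest of
them. Call $L\in\QQ[y_1,\dots,y_N]$ a {\em wheel polynomial} if it is
symmetric, translation invariant, homogeneous of degree $2g+s$, and vanishes to
order at least $s+1$ wherever $J_*+1-s$ of the variables coincide.

Consider curves with marked points $p_1,\dots,p_N,q_0,\dots,q_s$, and let
$D=\sum a_ip_i$. For $D'=q_l-q_0$ there are no $\psi$-terms in (\ref{hain}).
Hence there is a $1$-form $\gamma_l(D)$, linear in $a$, such that
\[ d\gamma_l(D)=2\theta(D,q_l-q_0),\qquad
\gamma_l(D)=\sum_\delta a_\delta a'_\delta\,\frac{d\varphi_\delta}{2\pi}
+\text{a smooth form}. \]
The second formula holds locally on $\M^{ct}_{g,N+s+1}$, with $\varphi_\delta$
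the argument of a local equation of $\delta$. To obtain $\gamma_l$, take the
indicated combination of global angular forms of the divisors and correct it by
a smooth $1$-form.

The class $\psi_{q_l}^{J_l}$ vanishes on each $\delta_S$ with $q_l\in S$ and
$|S|\leq J_l+1$, because the tail has only $|S|-2$ moduli. Represent this class
by a closed form $B_l$ which is zero near all such divisors. Put
\[ \Omega_L=\lan\,\Theta_g(D)\w\gamma_1(D)\w\dots\w\gamma_s(D),\,L\,\ran
\w B_0\w\dots\w B_s . \]
Let $X$ be the real oriented blow-up of $\M^{ct}_{g,N+s+1}$ along all boundary
divisors except those $\delta_S$ for which $S$ contains no $q_l$. The forms
$\gamma_l$ have no singularity on the excluded divisors. So $\Omega_L$ is
smooth on the orbifold with corners $X$, and it is closed by (\ref{van}).

\medskip

{\bf Proposition 1.} {\em The form $\Omega_L$ restricts to zero on every face
of $X$ lying over a divisor $\delta_S$.}

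\medskip

{\em Proof.} Some $q_l$ belongs to $S$. If $|S|\leq J_l+1$, then $B_l=0$ on the
face. Otherwise $S$ contains at least $J_*+1-s$ of the points $p_i$. On the
face, $\Theta_g(D)$ depends on their coefficients only through the sum. The
product $\gamma_1\w\dots\w\gamma_s$ acts on $L$ as a differential operator of
order $s$, so the result still vanishes on the corresponding diagonal. Now
apply $(*)$. $\square$

\medskip

Over $\M_g$, the space $X$ is a bundle of compact manifolds with corners of
dimension $2(N+s+1)$, and all its faces lie over the divisors $\delta_S$. By
Proposition 1, the fiber integral of $\Omega_L$ is closed. We denote its real
cohomology class by $\eta_L$. Its degree is
\begin{equation}\label{deg}
k=2g+s+2\sum_l J_l-2(N+s+1).
\end{equation}

Let $\hh=(h_0,\dots,h_s)$, where $h_v\geq 1$ and $\sum h_v=g$. Attaching $s$
curves ({\em leaves}) of genera $h_1,\dots,h_s$ to a curve (the {\em root}) of
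genus $h_0$ defines an immersion of
\[ \M_\hh=\M_{h_0,s}\times\M_{h_1,1}\times\dots\times\M_{h_s,1} \]
into $\Mb_g$. Integration over the $s$ normal circles gives the iterated
residue
\[ \Res_\hh: H^k(\M_g)\to H^{k-s}(\M_\hh)(-s), \]
which is a morphism of mixed Hodge structures \cite{De}.

\medskip

{\bf Theorem 2.} {\em Up to a sign independent of $L$ and $\hh$,
\begin{equation}\label{res}
\Res_\hh\eta_L=\Big\lan\ \sum_{\pi}\sgn(\pi)\sum_{I_0,\dots,I_s} b_1\cdots b_s\,
\bigotimes_{v=0}^s \operatorname{pr}_*\big(\Theta_{h_v}(D_v)\,
\psi_{q_{\pi(v)}}^{J_{\pi(v)}}\big),\ L\ \Big\ran .
\end{equation}
Here $\pi$ runs over the permutations of $\{0,\dots,s\}$, and
$I_0\sqcup\dots\sqcup I_s=\{1,\dots,N\}$. The $v$-th component carries
$q_{\pi(v)}$ and the $p_i$ with $i\in I_v$, the map $\operatorname{pr}$ forgets
these points, $D_v$ is the induced divisor of degree zero, and
$b_e=\sum_{i\in I_e}a_i$. In particular, the residue is a rational algebraic
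class.}

\medskip

{\em Proof.} Work in a tubular neighborhood of $\M_\hh$, in which the boundary
of $\Mb_g$ consists of $s$ coordinate hypersurfaces. Let $\zeta$ be a closed
form on $\M_\hh$ with compact support, and let $\chi_e$ be a cut-off function
equal to $1$ near the $e$-th hypersurface. Then
\[ \int_{\M_\hh}\zeta\w\Res_\hh\eta_L=
\pm\int \Omega_L\w\zeta\w d\chi_1\w\dots\w d\chi_s , \]
where the right integral is taken over the pull-back of $X$ to the
neighborhood. Apply the Stokes formula $s$ times. The faces over the $\delta_S$
give nothing by Proposition 1. A corner in which two faces over the same
hypersurface meet occurs twice, with opposite orientations. There remains the
integral of $\Omega_L\w\zeta$ over the corners of codimension $s$ formed by one
face over each hypersurface.

These corners correspond to the distributions of all marked points among the
$s+1$ components, and each is a bundle of $s$-dimensional tori over the
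corresponding stratum. The forms $\Theta_g(D)$, $B_l$, $\zeta$ come from the
base of the bundle. The integral of $\gamma_1\w\dots\w\gamma_s$ over a fiber is
the determinant of the periods
\[ b_e\cdot\big([\,q_l \text{ lies on leaf } e\,]-
[\,q_0\text{ lies on leaf } e\,]\big),\qquad 1\leq e,l\leq s, \]
where the brackets take the values $1$ and $0$. It equals $b_1\cdots b_s$ times
the determinant of the incidence matrix of $q_0,\dots,q_s$ with the components.
The latter is $\sgn(\pi)$ if each component $v$ carries exactly one point
$q_{\pi(v)}$, and zero otherwise. Finally,
$\Theta_g(D)=\prod_v\Theta_{h_v}(D_v)$ on the stratum. $\square$

\section{KdV flows and Hodge integrals.}

In this section we study one component, of genus $h\geq 1$, with marked points
$p_1,\dots,p_N$, $o_1,\dots,o_\nu$ and $q$. Let $\bar\psi_e$ be the cotangent
class at $o_e$ pulled back from $\Mb_{h,\nu}$. For $J\geq 1$ and
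$r=(r_1,\dots,r_\nu)$ with all $r_e\geq 1$, take $N=J+1+\sum(r_e-1)$ and put
\[ R_J^r(a,b)=\frac1{N!}\int_{\Mb_{h,N+\nu+1}}\lambda_h\lambda_{h-1}\,
\Theta_h\Big(\sum a_ip_i+\sum b_eo_e\Big)\,\psi_q^J\prod_e\bar\psi_e^{r_e}. \]
This is a polynomial on the hyperplane $\sum a_i+\sum b_e=0$. Through
$a_i=\p_{y_i}$, $b_e=\p_{t_e}$ it defines a functional on translation invariant
polynomials $F(y_1,\dots,y_N;t_1,\dots,t_\nu)$ symmetric in $y$. Let $\F_J$ be
the space of those $F$ which vanish whenever $J$ of the variables $y_i$
coincide.

We write functionals in symbolic notation: the product
\[ x(y_1)\cdots x(y_N)\,u_1(t_1)\cdots u_\nu(t_\nu)\quad\text{stands for}\quad
F(y_1,\dots,y_N;t_1,\dots,t_\nu), \]
and the factors may be differentiated and integrated in their arguments. Thus
$x'(0)x(\e)^2$ means $(\p_{y_1}F)(0,\e,\e)$, and any expression divisible by
$x(y)^J$ vanishes on $\F_J$. Introduce
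\[ \Phi_J(x_0,x_1)=\frac1{J!}\sum_{i=1}^{J}\frac{x_0^i\,x_1^{J+1-i}}{i(J+1-i)}, \]
\[ \Xi_J(y,y')=\p_y\p_{y'}\Phi_J(x(y),x(y'))
=\frac{x'(y)x'(y')}{J!}\cdot\frac{x(y)^J-x(y')^J}{x(y)-x(y')} , \]
and $c_h=|B_{2h}|/(2h)!\neq 0$, where $B_{2h}$ is the Bernoulli number.

\medskip

{\bf Theorem 3.} {\em On the space $\F_J$ we have
\begin{equation}\label{rod}
R_J^r=-\frac{c_h}{2}\,\p_\e^{\,2h+\nu-2}\Big|_{\e=0}\ \Xi_J(0,\e)
\prod_{e=1}^{\nu}\int_0^\e\frac{(x(\e)-x(t))^{r_e-1}}{(r_e-1)!}\,u_e(t)\,dt .
\end{equation}}

\medskip

{\em Proof.} {\bf 1.} Let $\nu=0$. A symmetric polynomial on the hyperplane
$\sum a_i=0$ is the same thing as a local functional of $x(y)$. We use two
results of Buryak \cite{Bu1} on the double ramification hierarchy of the total
Chern class of the Hodge bundle: its Hamiltonians commute, and the first of them
is the Hamiltonian of the intermediate long wave equation. In the terms
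containing $\lambda_h\lambda_{h-1}$, these statements read
\[ \mathcal X_1R_J=\mathcal X_JR_1,\qquad
R_1=\frac{c_h}{2}\int x\,x^{(2h)}dy, \]
where $\mathcal X_J$ is the derivative along the flow $\dot x=x^Jx'/J!$. These
equations determine $R_J$, because a local functional which is homogeneous of
positive degree in the derivatives and is annihilated by $\mathcal X_1$ is zero
\cite{LZ, Bu2}.

Put $x_0=x(y)$, $x_1=x(y+\e)$. Then $\mathcal X_I\int\Phi_J(x_0,x_1)\,dy$ is the
integral of a polynomial $1$-form in $x_0,x_1$ whose differential is
\[ \frac{(x_1^I-x_0^I)(x_1^J-x_0^J)}{I!\,J!\,(x_1-x_0)}\ dx_0\w dx_1 . \]
This is symmetric in $I$ and $J$, and hence so is the functional. Since
$\Phi_1=x_0x_1$, we conclude that
$R_J=\frac{c_h}{2}\p_\e^{2h}|_{\e=0}\,\Phi_J(x(0),x(\e))$. By translation
invariance, $\Xi_J(0,\e)=-\p_\e^2\Phi_J(x(0),x(\e))$, which gives (\ref{rod}).

\smallskip

{\bf 2.} Next we derive two recursions; they are variants of the formulas in
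\cite{BSSZ}. Take $D'=o_e-q$ in (\ref{van}) and (\ref{hain}). Write $a_S$ for
the total coefficient of the points of $S$ in the divisor. We get
\begin{equation}\label{rel}
\lambda_h\lambda_{h-1}\Theta_h\cdot\Big(b_e\psi_e-
\sum_{o_e\in S,\ q\notin S}a_S\delta_S+\sum_{q\in S,\ o_e\notin S}a_S\delta_S
\Big)=0 .
\end{equation}
Here $\psi_e=\bar\psi_e+\sum\delta_S$, the sum being over the sets $S$ which
contain $o_e$ and no other $o_f$.

We multiply (\ref{rel}) by $\psi_q^J$ and by one of two monomials. In case (A)
it is $\prod_f\bar\psi_f^{r_f}$. In case (B) we take $e=\nu$ and the pull-back
of $\prod_{f<\nu}\psi_f^{r_f}$ from $\Mb_{h,\nu-1}$ (or $1$, if $\nu=1$); its
product with $\bar\psi_\nu$ is $\bar\psi_\nu\prod_{f<\nu}\bar\psi_f^{r_f}$.
As all $r_f\geq 1$, the monomial vanishes on $\delta_S$ as soon as $S$ contains
two of the points that occur in it.

In a surviving term with $q\in S$, the set $S$ therefore contains at most one
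point $o_f$. The factor $\psi_q^J$ forces $S$ to contain at least $J$ points
$p_i$, and by $(*)$ the term vanishes on $\F_J$. In a surviving term with
$q\notin S$, the integrand comes from the component of genus $h$, so that
$|S|=2$. The set $\{o_e,p_i\}$ has the coefficient $b_e-(b_e+a_i)=-a_i$. In
case (B) there are also the sets $\{o_\nu,o_f\}$, with the coefficients
$-(b_\nu+b_f)$. Thus on $\F_J$:

\smallskip
(A) {\em $R_J^{(\dots,r_e+1,\dots)}$ with $u_e=U'$ equals
$R_J^{(\dots,r_e,\dots)}$ with $u_e=x'U$.}

(B) {\em $R_J^{(r_1,\dots,r_{\nu-1},1)}$ with $u_\nu=U'$ equals the derivative
of $R_J^{(r_1,\dots,r_{\nu-1})}$ along $\dot x=Ux'$, $\dot u_f=(Uu_f)'$.}
\smallskip

These rules determine all the $R_J^r$ on $\F_J$ from the case $\nu=0$. Indeed,
$\p_{t_e}$ maps $\F_J$ onto itself: one can integrate in $t_e$ starting from
the mean of the $y_i$. The right-hand sides of (A) and (B) are the values of
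the preceding functionals on
\[ (\p_{y_N}F)|_{y_N=t_e}\qquad\text{and}\qquad
\sum_i(\p_{y_i}F)|_{t_\nu=y_i}+\sum_{f<\nu}\p_{t_f}(F|_{t_\nu=t_f}). \]
Both polynomials belong to $\F_J$ if $F$ does. For the sum over $i$, note that
on a diagonal the terms of the coinciding variables add up to a derivative
tangent to this diagonal.

\smallskip

{\bf 3.} It remains to check (A) and (B) for the right-hand side of
(\ref{rod}). Integration by parts gives
\[ \int_0^\e\frac{(x(\e)-x)^{r-1}}{(r-1)!}\,x'U\,dt=
\int_0^\e\frac{(x(\e)-x)^{r}}{r!}\,U'dt+\frac{(x(\e)-x(0))^r}{r!}\,U(0). \]
The product of the last term with $\Xi_J(0,\e)$ is divisible by
$x(\e)^J-x(0)^J$ and vanishes on $\F_J$. This proves (A). For (B), let
$E(y,y')$ be the product of $\Xi_J$ and the first $\nu-1$ integrals, with
$0,\e$ replaced by $y,y'$. The variation in (B) is the Lie derivative along
$U\p_y$, with $x$ regarded as a function and the $u_f$ as $1$-forms. So the
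variation of $E$ is $\p_y(U(y)E)+\p_{y'}(U(y')E)$. By translation invariance,
its value at $(0,\e)$ equals $\p_\e\big((U(\e)-U(0))E(0,\e)\big)$, as
required. $\square$

\medskip

We now introduce the classes on which the residues will be tested. For
$\nu\geq 1$ and a partition $\mu=(\mu_1,\dots,\mu_\ell)$, let
$Z(\mu)\in H^*(\Mb_{h,\nu})$ be the push-forward from $\Mb_{h,\nu+\ell}$ of
\[ \lambda_h\lambda_{h-1}\,\psi_1\cdots\psi_\nu\,
\psi_{\nu+1}^{\mu_1+1}\cdots\psi_{\nu+\ell}^{\mu_\ell+1}. \]
This product vanishes on the whole boundary. Hence $Z(\mu)$ lifts to a class
with compact support in $\M_{h,\nu}$; we fix such a lift. Put
$r(\mu)=(1,\dots,1,\mu_1+1,\dots,\mu_\ell+1)$.

\medskip

{\bf Proposition 2.} {\em Let $N=J+1+|\mu|$. On $\F_J$ we have
\begin{equation}\label{kappa}
\frac1{N!}\int_{\Mb_{h,N+\nu+1}} Z(\mu)\,\Theta_h\,\psi_q^J
=R_J^{r(\mu)}-\sum_{i=1}^{\ell}R_{J+\mu_i}^{r(\mu\setminus\mu_i)},
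\end{equation}
where on the right $b_e=0$, that is $u_e=1$, for $e>\nu$.}

\medskip

{\em Proof.} By the projection formula, the left-hand side is the integral
defining $R_J^{r(\mu)}$ with $\psi_q$ replaced by the class $\tilde\psi_q$
pulled back under forgetting the $o_e$ with $e>\nu$. The monomial
$\prod\bar\psi_e^{r_e}$ kills tails with two points $o_e$. After multiplication
by it we therefore have
\[ \tilde\psi_q^J=\psi_q^J-\sum_{e>\nu}\delta_{\{o_e,q\}}\,\tilde\psi_q^{J-1}. \]
Identify $\delta_{\{o_e,q\}}$ with the moduli space without $o_e$. Then
$\bar\psi_e$ becomes the class $\hat\psi_q$ pulled back under forgetting the
$p_i$. In the presence of the factor $\hat\psi_q^{r_e}$, the remaining
$\bar\psi_f$ may be pulled back from the space without $q$, and $\tilde\psi_q$
may be replaced by $\psi_q$. The difference $\psi_q-\hat\psi_q$ is the sum of
the $\delta_S$ where $S$ consists of $q$ and some of the $p_i$. The product
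$\delta_S\psi_q^{J-1}$ is zero unless there are at least $J$ such $p_i$. By
$(*)$, we may replace $\hat\psi_q^{r_e}\psi_q^{J-1}$ by $\psi_q^{J+r_e-1}$.
$\square$

\medskip

{\em Remark.} As a check, allow a part $\mu_i=0$, with $\mu=(0)$. By
(\ref{rod}), the first term of (\ref{kappa}) is then $2h-1+\nu$ times the
second. The difference is the factor $2h-2+\nu$ of the dilaton equation.

\section{Wheel polynomials.}

From now on we fix integers $s\geq 1$, $n\geq 0$, $j\geq 2n+4s$, and a
partition $\mu$ with $\ell\geq 0$ parts satisfying $2n\leq\mu_i<j-s$. Put
$J_l=2(j-l)-1$ for $l=0,\dots,s$, and
\[ \Lambda=(j,\,j,\,j-1,\,j-1,\,\dots,\,j-s,\,j-s,\,\mu_1,\dots,\mu_\ell), \]
\[ K=2s+2+\ell,\qquad m=n+|\mu|,\qquad N=|\Lambda|+n=\sum_l(J_l+1)+m . \]
The degree (\ref{deg}) is then $k=2g-4-3s-2m$, as in Theorem 1.

Place $|\Lambda|$ of the $N$ variables in the boxes of the Young diagram of
$\Lambda$, and call the others $y'_1,\dots,y'_n$. Let $C_1,\dots,C_j$ be the
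columns of the diagram; the first $2n$ of them have the full length $K$. Let
$\Delta(C)$ be the Vandermonde product of the variables in $C$. Given a
homogeneous translation invariant polynomial $F$, put
\begin{equation}\label{L}
L=\operatorname{Sym}\Big[\,F\cdot\prod_{c=1}^{j}\Delta(C_c)^2\cdot
\prod_{i=1}^n\ \prod_{y\in C_{2i-1}\cup C_{2i}}(y'_i-y)^2\Big].
\end{equation}
Symmetrized products of squared Vandermonde determinants are the standard
solutions of wheel conditions \cite{FS, RR}. The last factor in (\ref{L})
serves to keep the $y'_i$ apart from the other variables.

Among any $J_*+1-s=2j-3s$ variables, at least $j+s$ belong to the diagram, and
so at least $s$ pairs of them share a column. Thus $L$ vanishes on their
diagonal to order at least $2s\geq s+1$. Consequently, {\em $L$ is a wheel
polynomial provided that its degree is $2g+s$.}

Consider a substitution into $L$ of the following kind. At most $n$ of the
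variables, called {\em light}, receive arbitrary values. All the others are
distributed among at most $K$ {\em heavy} values, with multiplicities forming a
partition $\tilde\Lambda$.

\medskip

{\bf Lemma 1.} {\em The result of the substitution is zero unless there are
exactly $n$ light variables and $K$ heavy values, and
$\tilde\Lambda\leq\Lambda$ in the dominance order.

Further, let $A(z;y')$ be a homogeneous translation invariant polynomial in $K$
heavy values $z$ with multiplicities $\Lambda$ and $n$ light values $y'$.
Assume it symmetric in $y'$ and in heavy values of equal multiplicity. Then $F$
of degree $\deg A$ can be chosen so that the substitution with
$\tilde\Lambda=\Lambda$ gives
\[ W(z)\,A(z;y')\prod_{i=1}^n w(y'_i), \]
where $W=\prod_{a<b}(z_a-z_b)^{2\Lambda_b}$ and
$w(y)=\prod_{a}(y-z_a)^4$.}

\medskip

{\em Proof.} Take a non-zero summand of the symmetrization. Suppose that in it
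exactly $e$ of the $y'_i$ are heavy. Then the diagram contains at most $e$
light variables. If $y'_i$ is heavy, each of the columns $C_{2i-1}$, $C_{2i}$
holds $K$ distinct values different from $y'_i$, and so contains a light
variable. Hence $2e\leq e$, and $e=0$. Thus the $y'_i$ are precisely the light
variables, and the first column displays $K$ heavy values. A value occurs in a
column at most once. So any $r$ values fill at most
$\sum_c\min(r,|C_c|)=\Lambda_1+\dots+\Lambda_r$ boxes, which means
$\tilde\Lambda\leq\Lambda$.

If $\tilde\Lambda=\Lambda$, all these inequalities are equalities, and $C_c$
consists of the $z_a$ with $\Lambda_a\geq c$. The explicit factors in (\ref{L})
turn into $W\prod w(y'_i)$. The power sums of the heavy values of a given
multiplicity are differences of power sums of columns. So $A$ is expressed by a
homogeneous polynomial in the $y'_i$ and the power sums of columns. To make
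this polynomial translation invariant, subtract the mean of $C_1$ from all the
variables. A constant multiple of the result is the required $F$. $\square$

\medskip

We rename the heavy values: $z_l,z'_l$ are the two of multiplicity $j-l$, for
$l=0,\dots,s$, and $\tau_1,\dots,\tau_\ell$ are those of multiplicities
$\mu_i$. The letter $z$ still denotes the whole collection. Put
\[ \rho_l=z'_l-z_l,\qquad \zeta_l=(z_l+z'_l)/2 . \]
Let $\PP_n$ be the degree $n$ part of the polynomial ring over $\QQ$ in
variables $X_{v,i}$ of degree $i$, where $0\leq v\leq s$ and $i\geq 1$. Its
dimension is $p_{s+1}(n)$. Write $\Av$ for the average over a segment. The
substitution
\[ X_{v,i}\mapsto \Av_{t\in[z_v,z'_v]}\frac{(-x(t))^i}{i!} \]
turns $Q\in\PP_n$ into a functional, in symbolic notation, on symmetric
polynomials in $y'_1,\dots,y'_n$. For a homogeneous symmetric polynomial $f$,
let $Q_f(z)$ be the value of this functional on
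\[ f(y'_1-\zeta_0,\dots,y'_n-\zeta_0)\prod_i w(y'_i). \]
It is a translation invariant homogeneous polynomial of degree $4Kn+\deg f$,
symmetric in heavy values of equal multiplicity.

\medskip

{\bf Lemma 2.} {\em Let $Q\neq 0$, and let $z^*$ consist of distinct rational
numbers. Then $Q_f(z^*)\neq 0$ for some $f$ of degree at most $4K^2n$.}

\medskip

{\em Proof.} The case $n=0$ is clear. Fix $z=z^*$, and let $T(f)$ be the value
of our functional on $f(y')\prod w(y'_i)$. It suffices to find a symmetric $f$
of degree at most $4K^2n$ with $T(f)\neq 0$, since it can then be expanded into
homogeneous components around $\zeta_0$. For a polynomial $\phi$ in one
variable,
\[ T\Big(\prod_i\phi(y'_i)\Big)=Q\big(P_{v,i}(\phi)\big),\qquad
P_{v,i}(\phi)=\Av_{[z_v,z'_v]}\frac{(-w\phi)^i}{i!}. \]
The differential $\xi_{v,i}$ of $P_{v,i}$ at $\phi=1$ is a non-zero multiple of
integration against $w^i$ over $[z_v,z'_v]$. A non-trivial combination of the
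$\xi_{v,i}$ with $i\leq i_0$ is integration against a piecewise polynomial
density. This density is not zero: the ends of the segments are distinct, and
its polynomial expression changes at one of them. It has at most $K-1$ pieces,
of degree at most $4Ki_0$, and so changes sign at most $4K^2i_0$ times. Hence
it is not orthogonal to all polynomials of degree at most $4K^2i_0$.

We can therefore choose $\chi_{v,i}$ of degree at most $4K^2i$ such that
$\xi_{v',i'}(\chi_{v,i})=\delta_{vv'}\delta_{ii'}$ for all $i'\leq i$. Put
$\phi=1+\sum_{v,\,i\leq n}\alpha_{v,i}\chi_{v,i}$, and give $\alpha_{v,i}$ the
weight $i$. Then
\[ P_{v,i}(\phi)-P_{v,i}(1)=\alpha_{v,i}+
(\text{linear terms of lower weight})+O(\alpha^2). \]
The Taylor expansion of $Q$ at the point $(P_{v,i}(1))$ contains only monomials
of weight at most $n$. Its part of lowest order is non-zero, and remains so
after this triangular substitution. So $T(\prod\phi(y'_i))$ contains a monomial
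in $\alpha$ of weight at most $n$. The coefficient of this monomial in
$\prod\phi(y'_i)$ is the required polynomial. $\square$

\section{From residues to lower bounds.}

We keep the data $s,n,j,\mu$ and the notation of Section 5.

\medskip

{\bf Theorem 4.} {\em If
\begin{equation}\label{budget}
2g\ \geq\ K(K-1)j+10K^2n+K^3/2,
\end{equation}
then $\beta(g,s,n+|\mu|)\geq p_{s+1}(n)$.}

\medskip

{\em Proof.} {\bf 1.} Let $V\subset\bigoplus_\hh H^{k-s}(\M_\hh)$ be the span of
the vectors $(\Res_\hh\eta_L)_\hh$ for all wheel polynomials $L$. By Theorem 2,
$V$ consists of algebraic classes, and it lies in the image of the residue map,
which is defined over $\QQ$. Morphisms of mixed Hodge structures are strict, and
$\Gr^W_{k+s}H^k(\M_g)$ is polarizable, hence semisimple. It follows that
$\beta(g,s,m)\geq\dim V$.

Given a monomial $Q\in\PP_n$, write $Q\cdot\prod_iX_{0,\mu_i}$ as
$\prod_v\prod_iX_{v,\mu^v_i}$, with partitions $\mu^0,\dots,\mu^s$. Define a
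class with compact support in $\M_\hh$ by
\[ Z_\hh(Q)=\bigotimes_{v=0}^s
\frac{-2\,Z(\mu^v)}{c_{h_v}\,(2h_v+\nu_v-2)!}, \]
where $\nu_v$ is the number of nodes on the $v$-th component plus the number of
parts of $\mu^v$. Extend the definition linearly. It is enough to show that for
each $Q\neq 0$ there are $L$ and $\hh$ with
$\int Z_\hh(Q)\Res_\hh\eta_L\neq 0$. We will take $L$ of the form (\ref{L}).

\smallskip

{\bf 2.} Let $Q$ be a monomial. We evaluate the integral by (\ref{res}),
(\ref{kappa}) and (\ref{rod}), first on the leaves and then on the root.

On the leaf $e$, the node has the coefficient $-b_e$. The factor of
(\ref{res}) belonging to this leaf, together with $b_e$, is a differential
operator in the $y_i$, $i\in I_e$. We apply it and set these variables equal to
$t_e$. After that, $b_e$ acts in the factor of the root as $\p_{t_e}$, so $t_e$
is the variable of the $e$-th node of the root. To use Theorem 3 on the leaf,
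replace each $y_i$, $i\in I_e$, by $y_i-t+t_e$. The resulting polynomial $U$ is
translation invariant in $(y_i,t)$, and $b_e$ acts on it as $-\p_t$. So the
integral in (\ref{rod}) attached to the node equals $U|_{t=0}-U|_{t=\e}$. At
every stage the polynomial vanishes when $J_*$ of the remaining variables $y_i$
coincide, so the results of Section 4 apply.

Put
\[ E_{J,\mu}(y,y')=\Xi_J(y,y')\prod_i\Av_{t\in[y,y']}
\frac{(x(y')-x(t))^{\mu_i}}{\mu_i!}. \]
If only the first term of (\ref{kappa}) is retained on each component, the
outcome is $\pm N!$ times the coefficient of $\prod_v\e_v^{2h_v-2}$ in the
polynomial
\begin{multline}\label{G}
G(\e)=\sum_\pi\sgn(\pi)\,E_{J_{\pi(0)},\mu^0}(0,\e_0)\\
\times\prod_{e=1}^s\Av_{t_e\in[0,\e_0]}
\frac{E_{J_{\pi(e)},\mu^e}(t_e,t_e+\e_e)-E_{J_{\pi(e)},\mu^e}(t_e-\e_e,t_e)}{\e_e},
\end{multline}
where the symbolic expression is evaluated on $L$.

\smallskip

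{\bf 3.} Expand all terms, including the omitted ones, into products of values
of $x$. Each component contributes a segment. Declare heavy the $2s+2$ ends of
the segments and the integration variables attached to the parts of $\mu$.
Declare light the arguments equal to the integration variables attached to the
factors of $Q$; there are at most $n$ of them. Exactly one factor $x$ is
differentiated at each end. Since $L$ is symmetric, each term is therefore
obtained from a substitution as in Lemma 1 by differentiating and integrating
in the substituted values.

The omitted terms of (\ref{kappa}) have either fewer than $n$ light variables
or fewer than $K$ heavy values, so they vanish. In (\ref{G}), there are $n$
light variables only if the summand $(-x(t))^i$ is chosen from every binomial
$(x(y')-x(t))^i$ attached to $Q$. The ends have total multiplicity at least
$\sum(J_l+1)=\Lambda_1+\dots+\Lambda_{2s+2}$. Dominance forces equality, and so
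the same choice must be made in the binomials attached to $\mu$. Dominance also
implies $\sum\tilde\Lambda_a^2\leq\sum\Lambda_a^2$, so only the middle term
$x_0^{j-l}x_1^{j-l}$ of each $\Phi_{J_l}$ contributes. Thus
$\tilde\Lambda=\Lambda$ in all non-zero terms.

The surviving part of $E_{J,\mu}(y,y')$ is symmetric in $y,y'$. Hence $G$ is
even in $\e_1,\dots,\e_s$. It is homogeneous of degree $2g-2s-2$, and so even
in $\e_0$ too. All its monomials are therefore of the form
$\prod\e_v^{2h_v-2}$ with $h_v\geq 1$ and $\sum h_v=g$. Extend $G$ linearly to
all $Q\in\PP_n$. It remains to choose $L$, for a given $Q\neq 0$, so that $G$
is non-zero at one point. We take the point $\e_v=v+1$.

\smallskip

{\bf 4.} Let $z^*$ be a configuration of distinct rational numbers with
\[ (z_0,z'_0)=(0,1),\qquad (z_e,z'_e)=(t_e,t_e+\e_e),\qquad
t_e,\tau_i\in(0,1), \]
and take $f$ from Lemma 2. Put
\[ \sigma=\sum_{e=1}^s(\rho_e^2-\e_e^2\rho_0^2),\qquad
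\varrho=\sum_l\rho_l^2\Big/\sum_v\e_v^2, \]
\[ M(z)=\sigma^{2s+2}\cdot\prod_{l\neq v}(\rho_l^2-\e_v^2\varrho)^{s+2}\cdot
\prod_{e=1}^s(\zeta_e-\zeta_0)\cdot Q_f(z)\cdot\varrho^{\,d}, \]
where $l,v\in\{0,\dots,s\}$. Define $L$ by Lemma 1 with
$A=M(z)f(y'_1-\zeta_0,\dots,y'_n-\zeta_0)$. For $d=0$ the degree of $L$ has the
parity of $s$ and is at most
\[ K(K-1)j+2(4Kn+4K^2n)+4(s+1)+2s(s+1)(s+2)+s . \]
Since $K\geq 2s+2\geq 4$, this does not exceed $2g+s$, by (\ref{budget}). We
choose $d\geq 0$ so that the degree is exactly $2g+s$. Then $L$ is a wheel
polynomial.

By step 3, the term of $G$ corresponding to $\pi$ is computed, up to a non-zero
constant, as follows. Apply $\prod_{l=0}^s\p_{z_l}\p_{z'_l}$ to
$W A\prod w(y'_i)$. Make $[z_{\pi(v)},z'_{\pi(v)}]$ the $v$-th segment of
(\ref{G}), which has length $\e_v$. Then take the indicated averages and
differences. On all these configurations $\varrho=1$.

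If $\pi$ is not the identity, at least two of the factors
$\rho_l^2-\e_v^2\varrho$ vanish. Then $M$ vanishes to order at least $2s+4$,
while there are only $2s+2$ derivatives. So the term is zero.

If $\pi$ is the identity, these factors are non-zero constants, and $\sigma=0$.
All the derivatives must fall on $\sigma^{2s+2}$, and they produce the non-zero
constant $\pm(2s+2)!\prod_l(\p\sigma/\p\rho_l)^2$. Averaging over the light
values produces a second factor $Q_f(z)$. Finally,
\[ \zeta_e-\zeta_0=t_e-\tfrac12\pm\tfrac12\e_e,\qquad
0\leq t_e\leq 1,\quad \e_e\geq 2, \]
has the same sign as that with which the segment enters (\ref{G}). Therefore
$G(1,2,\dots,s+1)$ is a non-zero multiple of
\[ \sum_{\pm,\dots,\pm}\ \int_{[0,1]^{s+\ell}}
W(z)\,Q_f(z)^2\prod_{e=1}^s|\zeta_e-\zeta_0|\ dt\,d\tau . \]
The integrands are non-negative, and the one with all signs $+$ is positive at
$z^*$. Hence $G\neq 0$. $\square$

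\section{Some consequences.}

{\em Proof of Theorem 1.} For part (a), take $\mu$ empty, $n=m$ and $j=2m+4s$.
Then $K=2s+2$, and the right-hand side of (\ref{budget}) is at most
$12K^2(m+s)=48(s+1)^2(m+s)$.

For part (b), put $\ell=2s+1$, so that $K=4s+3$ and $K-1=2\ell$. The values
$m<2\ell$ are covered by (a) when $g$ is large. For $m\geq 2\ell$, take
$\delta\leq 1/(8\ell)$, $n=\lfloor\delta m\rfloor$ and
$j=\lceil m/\ell\rceil+4s$. Let $\mu$ be the partition of $m-n$ into $\ell$
parts that differ by at most $1$. The assumptions of Section 5 hold. The
right-hand side of (\ref{budget}) is at most $(2K+10K^2\delta)\,m$ plus a
constant depending on $s$. Since $K\alpha<1$, we can fix $\delta$ so small that
this is at most $2g$ for all large $g$ and all $m\leq\alpha g$. $\square$

\medskip

{\bf Corollaries.} {\em Given $\epsilon>0$, there is $c>0$ such that the
following holds for all sufficiently large $g$.

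(1) The group $H^k(\M_g)$ is not pure, and in particular is not spanned by
algebraic classes, for every $k$ with $(\frac{20}{11}+\epsilon)g\leq k\leq 2g-9$.

(2) If in addition $k\leq(2-\epsilon)g$, then
\[ \dim\, H^k(\M_g)/W_kH^k(\M_g)\ \geq\ e^{c\sqrt g}. \]
For odd $k$, the fraction $\frac{20}{11}$ can be replaced by $\frac{12}{7}$.

(3) For some $k<2g$, the mixed Hodge structure $H^k(\M_g)$ has at least
$\lfloor g^{1/3}/18\rfloor$ different weights.}

\medskip

{\em Proof.} For (1) and (2), apply Theorem 1(b) with $s=1$ to odd $k$ and with
$s=2$ to even $k$, and recall that $\log p_1(m)\sim\pi\sqrt{2m/3}$. For (3), put
$r=\lfloor g^{1/3}/3\rfloor$ and $k=2g-4-r$. For each $s\equiv r \pmod 2$ with
$1\leq s\leq r/3$, take $m=(r-3s)/2$. Then
$24(s+1)^2(s+m)\leq 16r^3/3\leq g$, so the weight $k+s$ occurs by Theorem 1(a).
There are at least $\lfloor r/6\rfloor$ such values of $s$. $\square$

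\end{document}
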